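\documentclass{amsart}
\usepackage{amssymb}
\usepackage{esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[$C^1$-Regularity of Bingham Flows]{$C^1$-Regularity of Bingham Flows in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary incompressible flows of yield stress fluids in two dimensions. For a class of constitutive laws that contains the Bingham, Casson and shear-thinning Herschel--Bulkley models, we show that the velocity is continuously differentiable, also across the boundary of the rigid zones. For Bingham fluids with no-slip conditions we obtain $C^1$-regularity up to the wall. The main tool is a maximum principle for two explicit combinations of vorticity and shear rate.
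\end{abstract}
\maketitle

\section{Introduction}

\subsection{History and Context}
A Bingham fluid moves like a rigid body wherever its stress stays below a threshold $g>0$, and flows with viscosity $\mu>0$ elsewhere. In the formulation of Duvaut and Lions \cite[Chapter VI]{DL}, a slow stationary flow driven by a force $f$ minimizes
\begin{equation*}
\int_\Omega \Big(\frac{\mu}{2}\rho^2+g\rho-f\cdot v\Big)\,\mathrm{d}x,\qquad \rho=\rho[v]:=\sqrt2\,|e(v)|,
\end{equation*}
among divergence-free fields $v$. Here $e(v)=\frac12(\nabla v+\nabla v^T)$ is the strain rate and $\rho$ is the shear rate. The integrand is not differentiable at $\rho=0$. As a result a free boundary separates the rigid zone $\{\rho=0\}$ from the flowing zone, and the ellipticity ratio of the equation blows up there.

The regularity theory for this problem is due to Fuchs and Seregin. They proved interior $W^{2,2}$-regularity and \emph{partial} $C^1$-regularity, and in two dimensions the strain rate is known to be continuous, see \cite{Ser,FS98,FS00}. A recent account is given in the introduction of \cite{FK}. These results leave open whether $v$ is $C^1$, or even Lipschitz, at the free boundary. The missing quantity is the vorticity, and it cannot be recovered from the known information. Indeed, near the origin the field $x^\perp\log|\log|x||$ is divergence-free, lies in $W^{2,2}$ and has continuous strain rate, while its vorticity is unbounded.

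For two related problems the answer is known. Without a yield stress, planar flows of power-law type have H\"older continuous gradients, see \cite{SS,KMS,DKS}. If $e(v)$ is replaced by $\nabla v$ and incompressibility is dropped, $C^1$-regularity was proved by Tsubouchi \cite{Tsu}, following work of Giga and Tsubouchi \cite{GT}. This covers flows along a straight pipe. It relies on the fact that $|\nabla v|$ is a subsolution of a scalar equation, a structure which the symmetric gradient and the pressure destroy.

In this article we show that planar Bingham flows are $C^1$ everywhere. To our knowledge even the local Lipschitz bound is new. The proof supplies a substitute for the missing subsolution: if $f=0$ and $\omega$ denotes the vorticity, then both functions
\begin{equation}\label{eq:binghamP}
\frac{2}{\mu}\sqrt{g(g+\mu\rho)}\pm\omega
\end{equation}
obey the maximum principle. For $g=0$ this is the classical maximum principle for the vorticity of a Stokes flow.

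Several ingredients have a history. The vorticity is the Laplacian of the stream function. Treating the Laplacian by a second order argument, separately from the trace-free part of the Hessian, is how Caffarelli and Friedman \cite{CF} proved $C^2$-regularity for the planar biharmonic obstacle problem. We compute in the frame of slip lines from plasticity theory \cite{Hill}. Maximum principles for functions of the gradient in planar nonlinear elasticity were found by Bauman, Owen and Phillips \cite{BOP}. The passage from a maximum principle to continuity uses the circle arguments of Lebesgue and Morrey \cite{Mor}. At the wall we use linearization at infinity, as introduced by Chipot and Evans \cite{CE}.

\subsection{Model and Main Results}
A fluid is described by its flow curve $s$, which gives the shear stress as a function of the shear rate.

\begin{definition}[Admissible Flow Curves]\label{def:curve}
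A positive function $s\in C^2((0,\infty))$ is \emph{admissible} with exponent $p\in(1,2]$ if
\begin{enumerate}
\item the yield stress $g:=s(0+)$ is positive,
\item $s$ and the fluidity $\rho\mapsto\rho/s(\rho)$ are concave,
\item $s(\rho)\rho^{1-p}$ lies between two positive constants for $\rho\ge1$.
\end{enumerate}
We set
\begin{equation}\label{eq:FK}
F(\rho):=\int_0^\rho s(t)\,\mathrm{d}t,\qquad
\kappa(\rho):=\sqrt{1-\frac{\rho s'(\rho)}{s(\rho)}},\qquad
K(\rho):=\int_0^\rho\kappa(t)\,\mathrm{d}t.
\end{equation}
\end{definition}

An admissible curve satisfies $s'>0$ and $s-\rho s'\ge g$, so that $g/s\le\kappa^2<1$. Since $(\rho/s)''=(-\rho s''-2\kappa^2s')/s^2$, condition (2) can be written as
\begin{equation}\label{eq:struct}
0\le-\rho s''\le2\kappa^2s'.
\end{equation}

\begin{example}
The Herschel--Bulkley law $s=g+\mu\rho^{p-1}$ with $1<p\le2$ is admissible, because $-\rho s''=(2-p)s'$ and $\kappa^2\ge2-p$. The case $p=2$ is the Bingham law, for which $K\pm\omega$ agrees with \eqref{eq:binghamP} up to an additive constant. The Casson law $s=(\sqrt g+\sqrt{\mu\rho})^2$ is admissible with $p=2$, because $-\rho s''=\frac12\kappa^2s'$.
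\end{example}

\begin{definition}[Flows]\label{def:flow}
Let $\Omega\subset\R^2$ be open and bounded, let $s$ be admissible and let $f\in L^q(\Omega;\R^2)$ with $\frac p{p-1}<q<\infty$. A divergence-free $v\in W^{1,p}(\Omega;\R^2)$ is a \emph{flow} with force $f$ if
\begin{equation}\label{eq:VI}
\int_\Omega F(\rho[u])-F(\rho[v])\,\mathrm{d}x\ge\int_\Omega f\cdot(u-v)\,\mathrm{d}x
\end{equation}
for all divergence-free $u\in W^{1,p}(\Omega;\R^2)$ such that $u-v$ has compact support in $\Omega$.
\end{definition}

\begin{theorem}[Interior Regularity]\label{thm:int}
Every flow $v$ lies in $C^1(\Omega)$. For each $\Omega'\Subset\Omega$ and all $x,y\in\Omega'$ with $0<|x-y|\le\frac12$ one has
\begin{equation*}
|\nabla v(x)|\le C,\qquad|\nabla v(x)-\nabla v(y)|\le C\big|\log|x-y|\big|^{-1/3},
\end{equation*}
where $C$ depends only on $s,q,\Omega,\Omega'$ and upper bounds for $\|\nabla v\|_{L^p}$ and $\|f\|_{L^q}$.
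\end{theorem}

\begin{theorem}[Maximum Principle]\label{thm:max}
Let $v$ be a flow with $f=0$ and let $\omega=\partial_1v_2-\partial_2v_1$. Then for each open set $O\Subset\Omega$ and both signs
\begin{equation*}
\max_{\overline O}\big(K(\rho)\pm\omega\big)=\max_{\partial O}\big(K(\rho)\pm\omega\big).
\end{equation*}
\end{theorem}

For the problem of Duvaut and Lions the regularity is global, with or without inertia. Let $V$ be the space of divergence-free fields in $W_0^{1,2}(\Omega;\R^2)$.

\begin{theorem}[Regularity up to the Wall]\label{thm:wall}
Let $\Omega\subset\R^2$ be a bounded domain with $C^3$-boundary, $s=g+\mu\rho$, $\iota\ge0$ and $f\in L^q(\Omega;\R^2)$ with $2<q<\infty$. Suppose that $v\in V$ satisfies \eqref{eq:VI} for all $u\in V$, with $f$ replaced by $f-\iota(v\cdot\nabla)v$. Then $v\in C^1(\overline\Omega)$.
\end{theorem}

Section \ref{sec:prelim} introduces a regularization that preserves \eqref{eq:struct}. Sections \ref{sec:max}, \ref{sec:lip} and \ref{sec:osc} contain a maximum principle, a Lipschitz bound and an oscillation bound for the regularized flows. Theorems \ref{thm:int} and \ref{thm:max} follow in Section \ref{sec:proof}, and Theorem \ref{thm:wall} in Section \ref{sec:wall}.

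\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We identify $\R^2$ with $\mathbb C$, so that $z\cdot z'=\re(\bar zz')$, and write
\begin{equation*}
D:=\partial_1+i\partial_2,\qquad\bar D:=\partial_1-i\partial_2,\qquad
E:=DD=\partial_{11}-\partial_{22}+2i\partial_{12}.
\end{equation*}
The Hessian is denoted by $\nabla^2$, and $\{\phi,\chi\}:=\partial_1\phi\,\partial_2\chi-\partial_2\phi\,\partial_1\chi$. We put $\alpha:=1-\frac2q\in(0,1)$ and omit the area and length elements in integrals.

A divergence-free field has the form $v=(-\partial_2\psi,\partial_1\psi)$. The stream function $\psi$ may be multivalued, but its derivatives are not. Setting $w:=E\psi$ we have
\begin{equation}\label{eq:compat}
\rho=|w|,\qquad\omega=\Delta\psi,\qquad D\omega=\bar Dw.
\end{equation}
The quantities $\nabla v$, $\nabla^2\psi$ and $(w,\omega)$ determine each other linearly. With $h:=(f_2,-f_1)$ one has $f\cdot v=h\cdot\nabla\psi$. Korn's inequality says that $\|\nabla^2\varphi\|_{L^m}\le C_m\|E\varphi\|_{L^m}$ for compactly supported $\varphi\in W^{2,m}$ and $1<m<\infty$.

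\subsection{Regularization}
For $0<\eps\le1$ let
\begin{equation*}
s_\eps(\rho):=\frac{\rho\,s(\rho)}{\rho+\eps s(\rho)}+\eps\rho,\qquad
T_\eps(z):=s_\eps(|z|)\frac z{|z|},\qquad T_\eps(0):=0,
\end{equation*}
and define $F_\eps,\kappa_\eps,K_\eps$ from $s_\eps$ as in \eqref{eq:FK}. Constants $c,C$ never depend on $\eps$ unless we write $C_\eps$.

\begin{lemma}[Regularized Curves, Proof in Appendix \ref{app}]\label{lem:curves}
The function $s_\eps$ satisfies \eqref{eq:struct} with $0<\kappa_\eps<1$, and $K_\eps\to K$ locally uniformly on $[0,\infty)$ as $\eps\to0$. The map $T_\eps$ is locally $C^{1,1}$, and its derivative is symmetric with eigenvalues in $[\eps,\eps+\eps^{-1}]$. Moreover
\begin{gather}
s_\eps'(\rho)\ge c(1+\rho)^{p-2}+\eps,\qquad s_\eps(\rho)\le C(1+\rho)^{p-1}+\eps\rho,\label{eq:growth}\\
K_\eps(\rho)s_\eps'(\rho)\ge c\rho^{(p-1)/2}\quad\text{for }\rho\ge2.\label{eq:Kgrowth}
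\end{gather}
\end{lemma}

\begin{lemma}[Regularized Flows, Proof in Appendix \ref{app}]\label{lem:flows}
Let $v$ be a flow and let $U\Subset\Omega$ be open with smooth boundary. There are smooth $h_\eps\to h$ in $L^q(U)$, with $h_\eps=0$ if $h=0$, and stream functions $\psi_\eps$ of class $C^3$ in $U$ such that
\begin{equation}\label{eq:EL}
\int_UT_\eps(E\psi_\eps)\cdot E\varphi=\int_Uh_\eps\cdot\nabla\varphi\qquad\forall\varphi\in C_0^\infty(U).
\end{equation}
Furthermore $\nabla^2\psi_\eps\rightharpoonup\nabla^2\psi$ in $L^p(U)$, and for small $\eps$
\begin{equation}\label{eq:basic}
\int_U|\nabla^2\psi_\eps|^p+\eps|\nabla^2\psi_\eps|^2+|h_\eps|^q\le C,
\end{equation}
where $C$ depends only on $s,q,U$ and upper bounds for $\|\nabla v\|_{L^p}$ and $\|f\|_{L^q}$.
\end{lemma}

\section{Slip Lines and the Maximum Principle}\label{sec:max}

In this section we show that the equation has a scalar structure when it is written in the right frame. Throughout Sections \ref{sec:max}--\ref{sec:osc} we fix a small $\eps$ and drop it from the notation. Thus $s,F,\kappa,K,\psi,h$ are the regularized objects, and $w,\rho,\omega$ belong to $\psi_\eps$.

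The functions $w$, $\omega$ and $\tau:=T_\eps(w)$ are $C^1$. With $X:=\bar D\tau$, an integration by parts turns \eqref{eq:EL} into
\begin{equation}\label{eq:X}
\int_U(X+h)\cdot\nabla\varphi=0\qquad\text{for all Lipschitz $\varphi$ with compact support in $U$.}
\end{equation}
Almost everywhere on $\{w=0\}$ one has $\nabla w=0$, and hence $X=\nabla\omega=\nabla\rho=0$ by \eqref{eq:compat}. This set therefore does not contribute to the integrals of derivatives below.

On $\{w\ne0\}$ write $w=\rho e^{i\theta}$, so that $\tau=se^{i\theta}$ with $s=s(\rho)$. The angle is only defined locally, but $\nabla\theta$ is a continuous curl-free field on $\{w\neq0\}$. Expressions containing $\nabla\theta$ are set to zero on $\{w=0\}$. We use the local frame $a:=e^{i\theta/2}$, $b:=ia$, and denote derivatives along $a$ and $b$ by subscripts. For a real function $m$,
\begin{equation*}
\bar D(me^{i\theta})=(m_a+m\theta_b)\,a+(m\theta_a-m_b)\,b.
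\end{equation*}
Choosing $m=\rho$ and $m=s(\rho)$ we obtain
\begin{equation}\label{eq:frame}
\begin{aligned}
\omega_a&=\rho_a+\rho\theta_b,&\qquad X\cdot a&=s'\rho_a+s\theta_b,\\
\omega_b&=\rho\theta_a-\rho_b,&X\cdot b&=s\theta_a-s'\rho_b.
\end{aligned}
\end{equation}

\begin{lemma}[Pointwise Identities]\label{lem:point}
Let $P^\pm:=\omega\pm K(\rho)$, $\beta:=\kappa s$ and
\begin{equation*}
Q^\pm:=s'\left(\frac{(P^\pm_a)^2}{1\pm\kappa}+\frac{(P_b^\pm)^2}{1\mp\kappa}\right)\ge\frac{s'}2|\nabla P^\pm|^2.
\end{equation*}
Then on $\{w\ne0\}$
\begin{equation}\label{eq:point}
X\cdot\nabla P^\pm=Q^\pm\pm\beta\{P^\pm,\theta\},\qquad
\{\rho,\theta\}\le\frac{Q^+}{4\rho s'},\qquad0\le\beta'\le\frac32s'.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:frame},
\begin{equation}\label{eq:Pder}
P_a^\pm=(1\pm\kappa)\rho_a+\rho\theta_b,\qquad P^\pm_b=\rho\theta_a-(1\mp\kappa)\rho_b.
\end{equation}
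The definition of $\kappa$ says that $\rho s'=(1+\kappa)(1-\kappa)s$. Therefore
\begin{align*}
X\cdot a\mp\beta\theta_b&=s'\rho_a+(1\mp\kappa)s\theta_b=\frac{s'}{1\pm\kappa}P_a^\pm,\\
X\cdot b\pm\beta\theta_a&=(1\pm\kappa)s\theta_a-s'\rho_b=\frac{s'}{1\mp\kappa}P_b^\pm.
\end{align*}
Multiplying by $P_a^\pm$ and $P_b^\pm$ respectively and adding gives the first claim. For the second we eliminate $\nabla\theta$ by means of \eqref{eq:Pder} and complete the squares:
\begin{equation*}
\rho\{\rho,\theta\}=\rho_aP_a^+-(1+\kappa)\rho_a^2-\rho_bP_b^+-(1-\kappa)\rho_b^2\le\frac{Q^+}{4s'}.
\end{equation*}
Finally $\beta^2=s^2-\rho ss'$ yields $2\kappa\beta'=\kappa^2s'-\rho s''$. By \eqref{eq:struct} this lies between $0$ and $3\kappa^2s'$.
\end{proof}

The Jacobians in \eqref{eq:point} can be integrated by parts, provided that the other factor vanishes fast enough at the zeros of $w$.

\begin{lemma}[Integrals of Jacobians]\label{lem:jac}
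Let $N$ be Lipschitz with compact support in $U$, and suppose that $|N|\le C_\eps\rho^2$ and $|\nabla N|\le C_\eps\rho$. Then $\int_U\{N,\theta\}=0$.
\end{lemma}

\begin{proof}
On the support of $N$ we have $|\nabla\theta|\le C_\eps/\rho$, so $\{N,\theta\}$ is bounded. Let $\chi_t:=\min\{1,(\rho/t-1)_+\}$. Since $\chi_tN$ has compact support in $\{w\ne0\}$, where $\nabla\theta$ is curl-free, $\int\{\chi_tN,\theta\}=0$. The term $N\{\chi_t,\theta\}$ is bounded uniformly in $t$ and vanishes outside $\operatorname{supp}N\cap\{t\le\rho\le2t\}$. The measure of this set tends to zero as $t\to0$.
\end{proof}

\begin{prop}[Maximum Principle with Force]\label{prop:max}
Let $O\Subset U$ be open and $M:=\max_{\overline O}\rho$. Then for both signs
\begin{equation*}
\max_{\overline O}\big(K(\rho)\pm\omega\big)\le\max_{\partial O}\big(K(\rho)\pm\omega\big)+\frac{C_q}{s'(M)}|O|^{\alpha/2}\|h\|_{L^q(O)}.
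\end{equation*}
\end{prop}

\begin{proof}
Since $(\psi,h)$ can be replaced by $(-\psi,-h)$, it suffices to bound $P^+$. Let $k>\max_{\partial O}P^+$ and define $\phi^\pm:=(P^\pm-k)_+$ in $O$, extended by zero. Put $A_k^\pm:=\{\phi^\pm>0\}$. As $P^-\le P^+$, both functions are Lipschitz with compact support, $A_k^-\subset A_k^+$, and
\begin{equation}\label{eq:diff}
0\le\phi^+-\phi^-\le2K(\rho)\le2\rho.
\end{equation}
Since $\beta\le C_\eps\rho$ and $0\le\beta'\le C_\eps$, Lemma \ref{lem:jac} applies to $N=\beta(\phi^+-\phi^-)$. This is the reason for using $\phi^+$ and $\phi^-$ together. We get
\begin{equation*}
\int\beta\{\phi^+-\phi^-,\theta\}=-\int\beta'(\phi^+-\phi^-)\{\rho,\theta\}\ge-\frac34\int_{A_k^+}Q^+,
\end{equation*}
where we used \eqref{eq:diff} and the two inequalities in \eqref{eq:point}. The identity in \eqref{eq:point} now gives
\begin{equation*}
\int X\cdot\nabla(\phi^++\phi^-)\ge\frac14\int_{A_k^+}Q^++\int_{A_k^-}Q^-\ge\frac{s'(M)}8\int|\nabla\phi^+|^2+|\nabla\phi^-|^2.
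\end{equation*}
By \eqref{eq:X} the left hand side equals $-\int_{A_k^+}h\cdot\nabla(\phi^++\phi^-)$. Hence
\begin{equation*}
\|\nabla\phi^+\|_{L^2}\le J|A_k^+|^{\alpha/2},\qquad J:=\frac{16\|h\|_{L^q(O)}}{s'(M)}.
\end{equation*}
For $l>k$ the Sobolev inequality $\|\phi^+\|_{L^2}\le\|\nabla\phi^+\|_{L^1}$ yields
\begin{equation*}
(l-k)|A_l^+|^{1/2}\le J\big(|A_k^+|^{1/2}\big)^{1+\alpha}.
\end{equation*}
Stampacchia's iteration lemma \cite[Lemma II.B.1]{KS} shows that $|A_l^+|=0$ as soon as $l>\max_{\partial O}P^++C_qJ|O|^{\alpha/2}$.
\end{proof}

\section{Lipschitz Regularity}\label{sec:lip}

To apply Proposition \ref{prop:max} we need a circle on which $\nabla^2\psi$ is under control. It is provided by a second order energy estimate. For Bingham fluids such an estimate is known, cf.\ \cite{FS00}, and we include a short proof for our class of laws. Define
\begin{equation*}
\E:=\sum_{k=1}^2\partial_k\tau\cdot\partial_kw=s'|\nabla\rho|^2+s\rho|\nabla\theta|^2,
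\end{equation*}
where the second expression is valid on $\{w\ne0\}$. From $\rho s'\le s$, \eqref{eq:compat} and \eqref{eq:frame} we infer
\begin{equation}\label{eq:E}
\frac{s'}2|\nabla\omega|^2\le s'|\nabla w|^2\le\E,\qquad|X|^2\le\frac{2s}\rho\E,\qquad X\cdot\nabla\omega=\E+\{s\rho,\theta\}.
\end{equation}
Fix concentric discs $B_R\subset B_{4R}\subset U$. From now on constants may depend on $R$ and on the bound in \eqref{eq:basic}.

\begin{lemma}[Energy Bound]\label{lem:energy}
One has $\int_{B_{3R}}\E\le C$.
\end{lemma}

\begin{proof}
Choose $\zeta\in C_0^\infty(B_{4R})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{3R}$ and $|\nabla\zeta|^2\le C\zeta$. By \eqref{eq:E} and Lemma \ref{lem:jac} with $N=\zeta s\rho$,
\begin{equation*}
\int\zeta X\cdot\nabla\omega=\int\zeta\E-\int s\rho\{\zeta,\theta\}.
\end{equation*}
Next, $\bar\tau D\omega=\bar\tau\bar Dw=\bar DF(\rho)+is\rho\bar D\theta$. Integrating by parts we find
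\begin{equation*}
\int\omega X\cdot\nabla\zeta=-\re\int\bar\tau(\omega E\zeta+D\omega D\zeta)
=\int F(\rho)\Delta\zeta-\omega\,\tau\cdot E\zeta-s\rho\{\zeta,\theta\}.
\end{equation*}
Hence \eqref{eq:X} with $\varphi=\zeta\omega$ reads
\begin{equation*}
\int\zeta\E=\int2s\rho\{\zeta,\theta\}+\omega\,\tau\cdot E\zeta-F(\rho)\Delta\zeta-h\cdot\nabla(\zeta\omega).
\end{equation*}
We absorb the terms containing $\nabla\theta$ and $\nabla\omega$ by Young's inequality, \eqref{eq:E} and \eqref{eq:growth}. As $F(\rho)\le s\rho$, we are left with
\begin{equation*}
\int\zeta\E\le C\int_{B_{4R}}s\,(\rho+|\omega|)+|h||\omega|+|h|^2(1+\rho)^{2-p}.
\end{equation*}
This is bounded by \eqref{eq:growth}, \eqref{eq:basic} and H\"older's inequality, since $q\ge\frac p{p-1}$.
\end{proof}

\begin{cor}[Lipschitz Bound]\label{cor:lip}
One has $|\nabla^2\psi|\le C$ in $B_{2R}$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:energy} and \eqref{eq:basic} there is $t\in(2R,3R)$ with $\int_{\partial B_t}(\E+\rho^p+|\omega|)\le C$. Since $|\nabla(1+\rho)^{p/2}|^2\le C\E$, it follows that $\rho\le C$ on $\partial B_t$. Then $|\nabla\omega|^2\le C\E$ on $\partial B_t$, so $|\omega|\le C$ there as well. Let $M:=\max_{\overline{B_t}}\rho$. Proposition \ref{prop:max} gives
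\begin{equation*}
K(\rho)+|\omega|\le C+\frac C{s'(M)}\qquad\text{in }\overline{B_t}.
\end{equation*}
If $M\ge2$, then $s'(M)\le s(M)/M\le C$, and so $K(M)s'(M)\le C$. Thus $M\le C$ by \eqref{eq:Kgrowth}. Now $s'(M)\ge c$, and the bound for $\omega$ follows.
\end{proof}

\section{Oscillation on Small Discs}\label{sec:osc}

Around each point there are small circles on which $\nabla^2\psi$ is almost constant. If the shear rate on such a circle is small, the maximum principle controls the whole disc. If it is not small, we show that the energy decays inside the disc.

By Corollary \ref{cor:lip} we have $s\le C$, $s'\ge c$ and $|\nabla w|^2+|\nabla\omega|^2\le C\E$ in $B_{2R}$. For discs $B_t(x)\Subset B_{2R}$ define the $C^1$-function
\begin{equation*}
G_x(t):=t^{2\alpha}+\int_{B_t(x)}\E+|h|^2,
\end{equation*}
and let $m_x(t)$ be the mean value of $(w,\omega)$ on $\partial B_t(x)$. The Cauchy--Schwarz inequality gives
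\begin{equation}\label{eq:circle}
\osc_{\partial B_t(x)}(w,\omega)\le C\sqrt{tG_x'(t)},\qquad|m_x'(t)|\le C\sqrt{G_x'(t)/t}.
\end{equation}

\begin{lemma}[Circles in the Flowing Zone]\label{lem:circle}
Let $0<\eta\le1$ and $|w_0|\ge\eta$. If $|w-w_0|\le\frac12|w_0|$ on $\partial B_t(x)$, then
\begin{equation}\label{eq:ode}
G_x(t)\le C\eta^{-1/2}\,tG_x'(t).
\end{equation}
\end{lemma}

\begin{proof}
Write $B=B_t(x)$, and let $\nu$ be its outer normal. We integrate the last identity in \eqref{eq:E} over $B$. Using \eqref{eq:X} and Lemma \ref{lem:jac} with radial cut-offs that converge to the indicator of $B$, we obtain for all constants $c_1,c_2$
\begin{equation*}
\int_B\E=\int_{\partial B}(\omega-c_1)(X+h)\cdot\nu-\int_Bh\cdot\nabla\omega-\oint_{\partial B}(s\rho-c_2)\,\mathrm{d}\theta.
\end{equation*}
The constant $c_2$ may be inserted because $w$ has winding number zero along $\partial B$. Take for $c_1$ and $c_2$ the values of $\omega$ and $s\rho$ at a point of $\partial B$.

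On $\partial B$ we have $|X|\le C\eta^{-1/2}\E^{1/2}$. By \eqref{eq:circle} the first term is therefore at most $C\eta^{-1/2}tG_x'(t)$. The second is at most $\frac12\int_B\E+C\int_B|h|^2$. For the third let $s_0:=s(|w_0|)\le C$. By concavity $\frac12s_0\le s\le\frac32s_0$ on $\partial B$, and $(s\rho)'\le2s$. Hence on $\partial B$
\begin{equation*}
|s\rho-c_2|\le Cs_0\sqrt{tG_x'(t)},\qquad|\nabla\theta|\le C(s_0\eta)^{-1/2}\E^{1/2},
\end{equation*}
and the third term is also at most $C\eta^{-1/2}tG_x'(t)$. It remains to note that $t^{2\alpha}+\int_B|h|^2\le Ct^{2\alpha}\le CtG_x'(t)$.
\end{proof}

\begin{prop}[Oscillation Bound]\label{prop:osc}
There are $r_0>0$, independent of $\eps$, and numbers $\sigma_\eps\to0$ such that for all $x_0\in B_R$ and $r<r_0$
\begin{equation*}
\osc_{B_r(x_0)}\nabla^2\psi\le C|\log r|^{-1/3}+\sigma_\eps.
\end{equation*}
\end{prop}

\begin{proof}
Set $\delta:=|\log r|^{-1/2}$ and $\eta:=L\delta^{2/3}$, where $L\ge1$ is a large constant to be fixed. The constants below do not depend on $L$, and we take $r_0$ so small that $\delta\le\eta\le1$. Since $G_{x_0}(\sqrt r)\le C$ by Lemma \ref{lem:energy}, there is $t_0\in[4r,\sqrt r]$ with
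\begin{equation*}
t_0G_{x_0}'(t_0)\le C\delta^2.
\end{equation*}
Let $m_0=(w_0,\omega_0):=m_{x_0}(t_0)$. For large $L$, \eqref{eq:circle} shows that $|(w,\omega)-m_0|\le C\delta\le\eta/2$ on $\partial B_{t_0}(x_0)$.

\emph{Case 1: $|w_0|<\eta$.} On this circle $K(\rho)\le\rho\le2\eta$. Proposition \ref{prop:max} with both signs yields
\begin{equation*}
K(\rho)+|\omega-\omega_0|\le3\eta+Ct_0^\alpha\le C\eta\qquad\text{in }B_{t_0}(x_0).
\end{equation*}
The unregularized curve satisfies $\kappa^2\ge g/s$. By the convergence in Lemma \ref{lem:curves} and Corollary \ref{cor:lip} we thus have $K(\rho)\ge c\rho-o(1)$ in $B_{2R}$, uniformly as $\eps\to0$. Hence $|w|\le C\eta+o(1)$ in $B_{t_0}(x_0)$, which proves the claim in this case.

\emph{Case 2: $|w_0|\ge\eta$.} Lemma \ref{lem:circle} gives $G_{x_0}(t_0)\le C\eta^{-1/2}\delta^2$. Fix $x\in B_r(x_0)$ and abbreviate $G=G_x$, $m=m_x$. Since $B_{t_0/2}(x)\subset B_{t_0}(x_0)$, the trace and Poincar\'e inequalities give
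\begin{equation}\label{eq:start}
G(t_0/2)+|m(t_0/2)-m_0|^2\le C\eta^{-1/2}\delta^2.
\end{equation}
We claim that \eqref{eq:ode} holds at every $t\le t_0/2$ with $|m(t)-m_0|\le\eta/4$. If the oscillation of $w$ on $\partial B_t(x)$ is at most $\eta/4$, this is Lemma \ref{lem:circle}. Otherwise $tG'(t)\ge c\eta^2\ge c\delta^2$ by \eqref{eq:circle}, and \eqref{eq:ode} follows from \eqref{eq:start}.

At each such $t$ we combine \eqref{eq:circle} and \eqref{eq:ode} to get $|m'|\le C\eta^{-1/4}G'/\sqrt G$. Consequently, if $|m-m_0|\le\eta/4$ on an interval $[t,t_0/2]$, then by \eqref{eq:start}
\begin{equation*}
|m(t)-m_0|\le|m(t_0/2)-m_0|+C\eta^{-1/4}\sqrt{G(t_0/2)}\le C\eta^{-1/2}\delta=CL^{-3/2}\eta.
\end{equation*}
Fix $L$ so large that the right hand side is at most $\eta/8$. The same bound holds at $t=t_0/2$ by \eqref{eq:start}, so by continuity it holds on all of $(0,t_0/2]$. Letting $t\to0$ we find $|(w,\omega)(x)-m_0|\le\eta/8$ for every $x\in B_r(x_0)$.
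\end{proof}

\section{Proof of Theorems \ref{thm:int} and \ref{thm:max}}\label{sec:proof}

We restore the index $\eps$.

\begin{proof}[Proof of Theorem \ref{thm:int}]
Choose a smooth open set $U$ with $\Omega'\Subset U\Subset\Omega$, and cover $\overline{\Omega'}$ by finitely many discs $B_R$ with $B_{4R}\subset U$. The bounds of Corollary \ref{cor:lip} and Proposition \ref{prop:osc} pass to the weak limit. Thus $\nabla^2\psi$ is bounded near $\overline{\Omega'}$, and its essential oscillation on $B_r(x_0)$ is at most $C|\log r|^{-1/3}$ for $x_0\in B_R$ and $r<r_0$. It therefore has a continuous representative with the asserted modulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Take $\Omega'=O$ in the previous proof. For fixed $r$, the averages of $\nabla^2\psi_\eps$ over $B_r(x_0)$ converge to those of $\nabla^2\psi$. They are uniformly Lipschitz in $x_0$, so the convergence is uniform on $\overline O$. By Proposition \ref{prop:osc} it follows that $\nabla^2\psi_\eps\to\nabla^2\psi$ uniformly on $\overline O$. Since $h_\eps=0$ and $K_\eps\to K$ locally uniformly, we can pass to the limit in Proposition \ref{prop:max}.
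\end{proof}

\section{On No-Slip Boundary Conditions}\label{sec:wall}

In this section we prove Theorem \ref{thm:wall}. We show that $v$ looks like a simple shear at small scales near the wall, and that the rate of this shear converges.

By scaling $v$ and $f$ we may assume $\mu=g=1$. The chain rule for subdifferentials provides a multiplier $Z\in L^\infty(\Omega;\mathbb C)$ with $|Z|\le1$ and $Z\cdot w=|w|$, cf.\ \cite[Chapter VI]{DL}. In terms of it, $v$ solves the linear Stokes system whose right hand side is $f-\iota\operatorname{div}(v\otimes v)$ plus the divergence of a bounded tensor. This lies in $W^{-1,m}$ for all $m<\infty$, so $v\in W^{1,m}(\Omega)$ for all $m<\infty$ by \cite[Theorem IV.6.1]{Galdi}. We may therefore absorb the convective term into $f\in L^q$. Then $v$ is a flow, and
\begin{equation}\label{eq:Z}
\int_\Omega(w+Z)\cdot E\varphi=\int_\Omega h\cdot\nabla\varphi\qquad\forall\varphi\in W_0^{2,2}(\Omega).
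\end{equation}
This equation is invariant under rotations and under the scaling $\psi(rx)/r^2$, $Z(rx)$, $rh(rx)$, which multiplies $\|h\|_{L^q}$ by $r^\alpha$.

Extend $v$ by zero. Near a point $\xi\in\partial\Omega$ we normalize $\psi$ to vanish outside $\Omega$. Let $d:=\dist(\cdot,\R^2\setminus\Omega)$ and $\Psi:=d^2/2$, and let $n$ be the inner normal. For small $r$ we have $\nabla^2\Psi=n(\xi)\otimes n(\xi)+O(r)$ in $\Omega\cap B_r(\xi)$. Define
\begin{equation*}
H(\xi,r)^2:=\min_{\gamma\in\R}\fint_{\Omega\cap B_r(\xi)}|\nabla^2\psi-\gamma\nabla^2\Psi|^2,
\end{equation*}
denote the minimizer by $\gamma(\xi,r)$, and set $\Hh:=H+r^{\alpha/2}(1+|\gamma|)$. The function $\gamma$ is continuous in $\xi$. We often omit $\xi$, since all estimates are uniform in it. The triangle inequality shows that
\begin{equation}\label{eq:step}
\Hh(r')+|\gamma(r')-\gamma(r)|\le C_\lambda\Hh(r)\qquad\text{for }\lambda r\le r'\le r.
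\end{equation}

\begin{lemma}[Excess Decay]\label{lem:decay}
For each $\eta>0$ there are $\lambda\in(0,\frac14)$, $\Lambda>1$ and $r_0>0$ such that $\Hh(\lambda r)\le\frac12\Hh(r)$ whenever $r\le r_0$ and
\begin{equation*}
\text{\rm(a)}\quad\Hh(r)\ge\Lambda\qquad\text{or}\qquad\text{\rm(b)}\quad|\gamma(r)|\ge\max\{\eta,\Lambda\Hh(r)\}.
\end{equation*}
\end{lemma}

\begin{proof}
If $\lambda^{\alpha/2}\le\frac18$ and $r_0$ is small, \eqref{eq:step} shows that $(\lambda r)^{\alpha/2}(1+|\gamma(\lambda r)|)\le\frac14\Hh(r)$. So it suffices to prove $H(\lambda r)\le\frac14\Hh(r)$. Suppose that this fails along sequences $\xi_j$, $r_j\to0$, $\Lambda_j\to\infty$, with values $\gamma_j$ and $\Hh_j$. We may assume that the same alternative holds for all $j$. In coordinates with $\xi_j=0$ and $n(\xi_j)=e_2$ put
\begin{equation*}
u_j(y):=\frac{(\psi-\gamma_j\Psi)(r_jy)}{r_j^2\Hh_j}.
\end{equation*}
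These functions vanish outside $\Omega/r_j$ and are bounded in $W^{2,2}(B_1)$. A subsequence converges weakly to some $u$ that vanishes for $y_2<0$.

Note that $E\Psi=-1+O(r_j)$ in $\Omega\cap B_{r_j}$. Let $z_j:=0$ in case (a) and $z_j:=-\gamma_j/|\gamma_j|$ in case (b). On $B_1\cap\Omega/r_j$ define
\begin{equation*}
W_j:=\frac{w(r_j\cdot)+\gamma_j}{\Hh_j},\qquad Z_j:=\frac{Z(r_j\cdot)-z_j}{\Hh_j},\qquad h_j:=\frac{r_jh(r_j\cdot)}{\Hh_j}.
\end{equation*}
By the definition of $\Hh$ we have $W_j-Eu_j\to0$ uniformly and $h_j\to0$ in $L^2$. Constants drop out of \eqref{eq:Z}, so
\begin{equation}\label{eq:rescaled}
\int(W_j+Z_j)\cdot E\varphi=\int h_j\cdot\nabla\varphi\qquad\forall\varphi\in W_0^{2,2}(B_1\cap\Omega/r_j).
\end{equation}
In case (a), $Z_j\to0$ uniformly. In case (b), monotonicity and Taylor expansion of $w\mapsto w/|w|$ at $-\gamma_j$ give
\begin{equation}\label{eq:Zj}
Z_j\cdot W_j\ge0,\qquad|Z_j|\le\frac2\eta|W_j|,\qquad
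\Big|Z_j-\frac{i\im W_j}{|\gamma_j|}\Big|\le\frac{C}{\eta\Lambda_j}|W_j|^2.
\end{equation}
These bounds remain true where $w=0$, since $\Hh_j|W_j|=|\gamma_j|$ there. In both cases we can pass to the limit in \eqref{eq:rescaled} and find
\begin{equation*}
\Delta^2u+4\sigma\,\partial_{1122}u=0\quad\text{in }B_1\cap\{y_2>0\}
\end{equation*}
for some $\sigma\in[0,1/\eta]$, with $u=\nabla u=0$ on $\{y_2=0\}$. By linear elliptic theory the $C^3$-norm of $u$ on the upper half of $B_{1/2}$ is at most $C_\eta$. With $\gamma_*:=\partial_{22}u(0+)$, the function $\tilde u:=u-\frac12\gamma_*(y_2)_+^2$ therefore satisfies $|\tilde u|+|y||\nabla\tilde u|\le C_\eta|y|^3$ in $B_{1/2}$.

Now repeat the definitions with $\gamma_j+\gamma_*\Hh_j$ in place of $\gamma_j$. We obtain functions $\tilde u_j\to\tilde u$ in $W^{1,2}(B_1)$ for which \eqref{eq:rescaled} remains valid. In case (b) so do the first two bounds in \eqref{eq:Zj}, with $\eta/2$ in place of $\eta$. Test with $\zeta^4\tilde u_j$, where $\zeta$ is a cut-off between $B_\lambda$ and $B_{2\lambda}$. Young's and Korn's inequalities give
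\begin{equation*}
\limsup_{j\to\infty}\int_{B_\lambda}|\nabla^2\tilde u_j|^2\le C_\eta\int_{B_{2\lambda}}\lambda^{-2}|\nabla\tilde u|^2+\lambda^{-4}\tilde u^2\le C_\eta\lambda^4.
\end{equation*}
Hence $\limsup_jH(\xi_j,\lambda r_j)/\Hh_j\le C_\eta\lambda$. This is a contradiction if $\lambda$ was chosen with $C_\eta\lambda<\frac14$.
\end{proof}

\begin{cor}[Global Lipschitz Bound]\label{cor:globlip}
One has $\nabla^2\psi\in L^\infty(\Omega)$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:decay} with $\eta=1$, and let $\gamma_k,\Hh_k$ be the values at $r=\lambda^kr_0$. By (a) and \eqref{eq:step}, $\Hh_k\le H_*$ for a constant $H_*$ independent of $k$ and $\xi$. By (b), $\Hh_{k+1}\le\frac12\Hh_k$ whenever $|\gamma_k|\ge\max\{1,\Lambda H_*\}$. Along any run of consecutive indices with this property, $\gamma_k$ thus changes by at most $2C_\lambda H_*$. So $\gamma_k$ is uniformly bounded, and $\fint_{B_r(\xi)}|\nabla^2\psi|^2\le C$ for all $\xi\in\partial\Omega$ and $r\le r_0$. For $x$ near $\partial\Omega$ we rescale $B_{d(x)}(x)$ to the unit disc and apply Theorem \ref{thm:int} to get $|\nabla^2\psi(x)|\le C$. Away from $\partial\Omega$ the theorem applies directly.
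\end{proof}

\begin{lemma}[Flows in a Half-Plane]\label{lem:liouville}
Let $u\in W^{2,\infty}_{loc}(\R^2)$ have bounded Hessian and vanish for $y_2<0$. Suppose that $u$ satisfies \eqref{eq:Z} locally in $\{y_2>0\}$, with $h=0$, $|Z|\le1$ and $Z\cdot Eu=|Eu|$. Then $u=\frac12\gamma(y_2)_+^2$ for some $\gamma\in\R$.
\end{lemma}

\begin{proof}
Let $\tau:=Eu+Z$, which is bounded. Fix $t\ne0$ and let $u^t,\tau^t$ be the difference quotients in the direction $e_1$. Then $\tau^t\cdot Eu^t\ge|Eu^t|^2$ and $|\nabla u^t|\le C$. Let $\zeta$ be a standard cut-off between $B_R$ and $B_{2R}$, and $A:=B_{2R}\setminus B_R$. Testing with $\zeta u^t$ and moving the difference quotient off $\tau$, we get
\begin{equation*}
\int\zeta|Eu^t|^2\le\|\tau\|_{L^\infty}\int_A\big|\partial_1(2D\zeta Du^t+u^tE\zeta)\big|\le C\|\nabla^2u^t\|_{L^2(A)}.
\end{equation*}
The last step uses Poincar\'e's inequality, as $u^t$ vanishes on half of $A$. Moreover $|\nabla^2u^t|^2-|Eu^t|^2=2\det\nabla^2u^t$ and
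\begin{equation*}
2\int\zeta\det\nabla^2u^t=-\int(\operatorname{cof}\nabla^2u^t)\nabla u^t\cdot\nabla\zeta\le C\|\nabla^2u^t\|_{L^2(A)}.
\end{equation*}
So $I(R):=\int_{B_R}|\nabla^2u^t|^2$ satisfies $I(2R)\ge I(R)+cI(R)^2$ for all $R$. If $I\not\equiv0$, then $I(R)\to\infty$ and eventually $I(2R)\ge5I(R)$. This contradicts $I(R)\le Ct^{-2}R^2$. Hence $u^t$ is affine and therefore zero, so $u=u(y_2)$.

Now test with $L^{-1}\chi(y_1/L)\phi(y_2)$, where $\phi\in C_0^\infty((0,\infty))$ and $0\le\chi\in C_0^\infty(\R)$ has integral one. Along a sequence $L\to\infty$ the corresponding horizontal averages of $-\re Z$ converge weakly$^*$ to a function $z(y_2)$ with $|z|\le1$ and $zu''=|u''|$. In the limit we obtain $\int(u''+z)\phi''=0$. Thus $u''+z$ is affine and bounded on $(0,\infty)$, hence constant. Its value determines $u''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
Let $\xi_j\in\partial\Omega$ and $r_j\to0$, and consider $\psi(r_jy)/r_j^2$ in coordinates with $\xi_j=0$ and $n(\xi_j)=e_2$. The Hessians are bounded by Corollary \ref{cor:globlip}, and locally equicontinuous in $\{y_2>0\}$ by Theorem \ref{thm:int}. Along a subsequence they converge locally uniformly there, and hence in $L^2_{loc}(\R^2)$, while the multipliers converge weakly$^*$. Lemma \ref{lem:liouville} applies to the limit. Since the sequences were arbitrary, we conclude that
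\begin{equation}\label{eq:vmo}
\Hh(\xi,r)+\big|\nabla^2\psi(\xi+rn(\xi))-\gamma(\xi,r)\,n(\xi)\otimes n(\xi)\big|\to0\qquad(r\to0),
\end{equation}
uniformly in $\xi$.

It remains to show that $\gamma(\cdot,r)$ converges uniformly. Let $\eta>0$ and take $\lambda,\Lambda,r_0$ from Lemma \ref{lem:decay}. By \eqref{eq:vmo} there is $r_1\le r_0$ with $\max\{\Lambda,C_\lambda\}\Hh(\xi,r)\le\eta$ for all $\xi$ and $r\le r_1$. Fix $\xi$ and let $\gamma_k:=\gamma(\xi,\lambda^kr_1)$. By \eqref{eq:step}, $|\gamma_{k+1}-\gamma_k|\le\eta$ for all $k$. By (b), these increments sum to at most $2\eta$ over each run of consecutive indices with $|\gamma_k|\ge\eta$. If all indices form one run, then $|\gamma_k-\gamma_0|\le2\eta$ for all $k$. Otherwise every maximal run is adjacent to an index with $|\gamma_k|<\eta$, so that $|\gamma_k|\le4\eta$ for all $k$. In both cases the oscillation of $\gamma(\xi,\cdot)$ on $(0,r_1]$ is at most $10\eta$.

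Thus $\gamma(\cdot,r)$ converges uniformly to a continuous function $\bar\gamma$ on $\partial\Omega$. By \eqref{eq:vmo} and Theorem \ref{thm:int}, $\nabla^2\psi$ extends continuously to $\overline\Omega$ with boundary values $\bar\gamma\,n\otimes n$.
\end{proof}

\section{Sharpness and Closing Remarks}

\begin{remark}[Integrability of the Force]
For Bingham fluids the condition $q>2$ cannot be relaxed to $q=2$. On a small disc around the origin let $\psi=(x_1^2-x_2^2)\log|\log|x||$. Then $|w|\ge1$ and $\nabla w\in L^2$. Hence \eqref{eq:Z} holds with $Z=w/|w|$ and $h=-\bar D(w+Z)\in L^2$, although $\nabla^2\psi$ is unbounded.
\end{remark}

\begin{remark}[Higher Regularity]
For $\mu=g=1$, the channel flow $v=(-\frac12(|x_2|-1)_+^2,0)$ is a flow with $f=0$ which is not $C^2$. We do not claim that the modulus of continuity in Theorem \ref{thm:int} is optimal.
\end{remark}

\begin{remark}[Time-Dependent Flows]
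Suppose that $v$ solves the evolutionary Bingham inequality of \cite{DL} in a domain as in Theorem \ref{thm:wall}, with $\partial_tv\in L^2(0,T;V)$ and $f\in L^2(0,T;L^q)$, $q>2$. Treating $\partial_tv$ as a force, we see that $v(t)\in C^1(\overline\Omega)$ for almost every $t$.
\end{remark}

\begin{remark}[Limits of the Method]
The function $\kappa$ is real only if $\rho s'\le s$, so shear-thickening laws are not covered. The identities \eqref{eq:frame} are specific to the plane, and we obtain no information on three-dimensional flows.
\end{remark}

\appendix
\section{Proof of Lemmas \ref{lem:curves} and \ref{lem:flows}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:curves}]
By concavity $s'(\rho)\ge\frac{s(L\rho)-s(\rho)}{(L-1)\rho}$ for $L>1$. For a large fixed $L$ and $\rho\ge1$ this is at least $c\rho^{p-2}$. Hence $s'\ge c(1+\rho)^{p-2}$ on $(0,\infty)$. The fluidity $\ell:=\rho/s$ satisfies
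\begin{equation}\label{eq:ell}
0<\ell'\le\frac1g,\qquad-\frac2g\le\rho\ell''\le0,\qquad\ell-\rho\ell'=\ell^2s'.
\end{equation}
The function $\Pi(x,y):=(x^{-1}+y^{-1})^{-1}$ is concave and increasing on $(0,\infty)^2$. Thus $s_\eps=\Pi(s,\rho/\eps)+\eps\rho$ and $\rho/s_\eps=\Pi(\ell+\eps,1/\eps)$ are concave. From $s_\eps/\rho=(\ell+\eps)^{-1}+\eps$ we compute
\begin{equation*}
s_\eps'=\frac{\ell^2s'+\eps}{(\ell+\eps)^2}+\eps\ge\frac12\min\{s',1\}+\eps,\qquad
s_\eps-\rho s_\eps'=\frac{\rho^2\ell'}{(\ell+\eps)^2}>0.
\end{equation*}
This proves $0<\kappa_\eps<1$, \eqref{eq:struct} and \eqref{eq:growth}. It also shows that $\kappa_\eps\to\kappa$ pointwise, so $K_\eps\to K$ locally uniformly.

The derivative of $T_\eps$ has the eigenvalues $s_\eps'$ and $s_\eps/\rho$, which lie in $[\eps,\eps+\eps^{-1}]$, and it is continuous at $0$. The second derivatives are bounded by a multiple of $|(s_\eps/\rho)'|+\rho|(s_\eps/\rho)''|$, which is bounded on bounded sets by \eqref{eq:ell}.

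Finally let $\rho\ge2$. The function $s_\eps(t)-ts_\eps'(t)$ is nondecreasing and at least $c$ at $t=1$. Hence $\kappa_\eps^2\ge c/s_\eps(\rho)$ on $[\rho/2,\rho]$, and $K_\eps(\rho)\ge c\rho\,s_\eps(\rho)^{-1/2}$. By \eqref{eq:growth} we have $\rho s_\eps'\ge cs_\eps$ and $s_\eps\ge\rho s_\eps'\ge c\rho^{p-1}$. This gives \eqref{eq:Kgrowth}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flows}]
Let $h_\eps$ and $v^\eps$ be mollifications of $h$ and $v$, with the radius tending to zero so slowly that $\eps\|\nabla v^\eps\|_{L^2(U)}^2\to0$. Let $\psi^\eps$ be the stream function of $v^\eps$. Set $\psi_\eps:=\psi^\eps+\varphi_\eps$, where $\varphi_\eps$ minimizes
\begin{equation*}
J_\eps(\varphi):=\int_UF_\eps(|E\psi^\eps+E\varphi|)-h_\eps\cdot\nabla\varphi\qquad\text{in }W_0^{2,2}(U).
\end{equation*}
Then \eqref{eq:EL} holds. We have $c\rho^p-C\le F_\eps(\rho)-\frac\eps2\rho^2\le F(\rho)$, and therefore
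\begin{equation*}
J_\eps(\varphi_\eps)\le J_\eps(0)\le\int_UF(|E\psi|)+o(1).
\end{equation*}
Together with Korn's inequality this yields \eqref{eq:basic}.

Let $\varphi\in W_0^{2,p}(U)$ be a weak limit point of $\varphi_\eps$. For $\eps\le\eps_0$ we have $F_\eps(\rho)\ge\int_0^\rho t/(\ell(t)+\eps_0)\,\mathrm{d}t$. The right hand side is convex and increasing in $\rho$, and it increases to $F(\rho)$ as $\eps_0\to0$. Lower semicontinuity and monotone convergence give
\begin{equation*}
\int_UF(|E\psi+E\varphi|)-h\cdot\nabla\varphi\le\int_UF(|E\psi|).
\end{equation*}
Since $z\mapsto F(|z|)$ is strictly convex, \eqref{eq:VI} forces $\varphi=0$.

For fixed $\eps$ the problem is uniformly elliptic, and its regularity in the plane is classical, cf.\ \cite{GM,KMS}. Difference quotients give $\psi_\eps\in W^{3,2}_{loc}$. Each $\partial_k\psi_\eps$ solves a linear fourth order equation whose coefficients, the derivative of $T_\eps$ at $E\psi_\eps$, are bounded and coercive. Caccioppoli's inequality and Gehring's lemma give $\psi_\eps\in W^{3,m}_{loc}$ for some $m>2$. So $E\psi_\eps$ is H\"older continuous, and then so are the coefficients. Schauder theory gives $\psi_\eps\in C^3$.
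\end{proof}

\end{document}
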